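\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\sx}{\mathsf x}
\newcommand{\sw}{\mathsf w}

\title{Relativistic stellar dynamics, Einstein--Vlasov system, time-periodic black holes, and limiting absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the spherically symmetric Einstein--Vlasov system for massive particles. We prove that it has asymptotically flat solutions that are periodic in time and not stationary. They consist of a Schwarzschild black hole and a pulsating shell of matter, and the period can be prescribed. The metric is $C^\infty$. The distribution function is nonnegative, compactly supported, and arbitrarily small in the Lipschitz norm. The shell can be built on any orbit in an open dense set of bound geodesics, so no weak-field assumption is made. The black hole can be replaced by any static spherical solution of compact support, which gives periodic solutions with a regular centre. We also prove that the Lipschitz class is the threshold in the H\"older scale: a solution with the same period and the same type of support that is small in $C^{1,\beta}$, $\beta>0$, is static. Both results come from the behaviour of a Birman--Schwinger operator on the continuous spectrum.
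\end{abstract}

\section{Introduction}\label{intro}
A cluster of stars that is very dense, or that surrounds a black hole, has to be described by general relativity. If collisions are neglected, the unknowns are a Lorentzian metric and a distribution function $f\geq0$ on its unit mass shell. With the speed of light and Newton's constant equal to one, they solve the Einstein--Vlasov system \cite{an},
\begin{equation}\label{ev}
G_{ab}=8\pi T_{ab},\qquad T_{ab}=\int p_ap_b\,f\,d{\rm vol}(p),\qquad f\ \text{is constant along geodesics}.
\end{equation}
Many static solutions are known, and numerical experiments show that stable ones pulsate when they are perturbed \cite{ar}, \cite{gu}. This raises the question whether an isolated system can pulsate exactly. That is, does \eqref{ev} have an asymptotically flat solution that is periodic in time and not stationary? A related question is whether a black hole with a small amount of bound matter must settle down to a stationary state. To our knowledge no periodic solution with bounded $f$ has been constructed before, with or without a black hole. In this paper we construct both kinds.

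Our starting point is the main idea of Weder's paper \cite{we} on the linearized plane-symmetric Vlasov--Poisson system. In energy-angle variables, the self-consistent field composed with the free resolvent is a sum of Cauchy integrals in the orbital frequency. This Birman--Schwinger operator is compact, and in H\"older spaces it remains so when the spectral parameter lies on the continuous spectrum. Weder deduces Landau damping from this fact. We apply it to a nonlinear problem, in which the points of the continuous spectrum are the harmonics of a periodic solution. The densities of the Cauchy integrals contain $\nabla f$. If $\nabla f$ is small in a H\"older norm the operator is small, and a periodic solution must be static. If $\nabla f$ is small only in the supremum norm, a Cauchy integral can be of order one, and the operator can have the eigenvalue one. Periodic solutions bifurcate from this eigenvalue.

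There are three obstacles to the bifurcation. First, a periodic field resonates with a dense set of orbits. We let $f$ vary only across a Cantor family of invariant tori of positive measure. The metric is still smooth, because of the integration over angular momenta. Second, the Einstein equations are quasilinear, and in the usual Schwarzschild coordinates the particle Hamiltonian is only one radial derivative smoother than the matter. We use Gaussian coordinates, where it is two derivatives smoother. Then a velocity averaging lemma shows that compactness survives the small divisors. Third, the higher harmonics must not resonate. This follows from an explicit formula for the self-interaction of a wave carried by one Schwarzschild orbit.

Our existence results are Theorem~\ref{main}, for black holes, and Corollary~\ref{regular}, for a regular centre. The absence of periodic solutions that are small in $C^{1,\beta}$ is Theorem~\ref{rigid}.

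The contents of the remaining sections are these. Subsection~\ref{prev} reviews earlier work. Section~\ref{prel} reduces the Einstein equations to ordinary differential equations and introduces energy-angle variables. In Section~\ref{resp} we write the problem as a fixed point equation and prove that its linearization is compact. Section~\ref{spec} contains the spectral analysis. The periodic solutions are constructed in Section~\ref{per}, and the H\"older case is treated in Section~\ref{lap}. Section~\ref{concl} has our conclusions, and Appendix~\ref{app} two auxiliary results.

\subsection{Previous results}\label{prev}
Several theorems exclude periodicity in general relativity. Time-periodic asymptotically flat vacuum spacetimes are stationary near infinity \cite{bst}, \cite{as}. Dafermos \cite{da} proved that, for a class of matter models that includes wave maps and charged scalar fields, a time-periodic spherically symmetric black hole is Schwarzschild or Reissner--Nordstr\"om. For Vlasov matter, static shells around black holes were constructed in \cite{re} and \cite{ja}. If $f$ is allowed to be a measure, an infinitely thin shell obeys an ordinary differential equation and can oscillate \cite{bo}. Phase mixing on a fixed background is proved in \cite{rs}, and Eo \cite{eo} recently obtained linear and nonlinear phase mixing estimates for \eqref{ev} near Schwarzschild.

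For the Vlasov--Poisson system, Kurth \cite{kurth} found explicit periodic solutions with unbounded $f$. For numerical results see \cite{lg}, \cite{rr}, and \cite{st}. Linear oscillations were studied with the Birman--Schwinger principle in \cite{ma}, \cite{hrs}, and \cite{ku}, and a relativistic version of the principle is in \cite{grs}. For light shells around a point mass, \cite{hrss} shows that the regularity of the steady state decides between linear oscillation and linear damping. Decay rates are proved in \cite{hs}.

We borrow several ideas besides that of \cite{we}. Lin and Zeng \cite{lz} obtained travelling waves near homogeneous plasmas by changing the distribution function near one resonance, and they showed that there are none under a smoother smallness condition. Our two theorems follow this pattern. A profile that varies only across nonresonant tori was proposed by Grad \cite{gr} for magnetic confinement; see also \cite{bl}. We treat invariant tori by Herman's method \cite{bost}. The Nash--Moser method was recently applied to a one-dimensional plasma in \cite{fr}.

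\section{Preliminaries}\label{prel}
\subsection{Notations and Definitions}
We put $\T=\R/2\pi\Z$. The norm of the Sobolev space $H^\sigma$ is $\|\cdot\|_\sigma$, and $(\cdot,\cdot)$ is the scalar product of $L^2$. We write $a\lesssim b$ if $a\leq Cb$. A prime is a derivative in $x$ and a dot is a derivative in $t$. For $\gamma>0$ we define the closed set
\[
\mathcal D_\gamma=\{\alpha\in\R:\ |k\alpha-n|\geq\gamma|k|^{-11/10}\ \text{for all }n\in\Z,\ k\in\Z\setminus\{0\}\}.
\]
Its complement in a fixed bounded interval has measure $O(\gamma)$.

We use tame spaces and smooth tame maps in the sense of Hamilton \cite{ha}. Products, compositions, inversion of diffeomorphisms, and the solution of ordinary differential equations are smooth tame operations on $C^\infty$ functions. We also apply these rules to functions with values in the Banach algebra of Lipschitz functions of a parameter. The proofs are unchanged, since the mean value formula expresses the difference quotients of a composition through those of its factors. We rely on the following three known results.
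\begin{enumerate}
\item[(NM)] \emph{The Nash--Moser theorem} (Theorems II.3.1.1 and III.1.1.1 of \cite{ha}). Let $\Phi$ be a smooth tame map from an open subset of a tame space into a tame space. Suppose that $D\Phi(p)$ is invertible for every $p$, and that $(p,h)\mapsto D\Phi(p)^{-1}h$ is continuous and tame. Then $\Phi$ is locally invertible, with smooth tame local inverses. Adjoining parameters gives an implicit function theorem, with local uniqueness.
\item[(AV)] \emph{The averaging lemma} \cite{dl}. If $\Xi,\Xi_0,\Xi_1\in L^2(\R^3)$ and $\partial_s\Xi+\xi\partial_x\Xi+\partial_\xi\Xi_1=\Xi_0$, then for $\phi\in C_0^\infty(\R)$,
\[
\Big\|\int\Xi\,\phi(\xi)\,d\xi\Big\|_{1/4}\lesssim\|\Xi\|_0+\|\Xi_0\|_0+\|\Xi_1\|_0 .
\]
A cutoff gives the same for $s\in\T$.
\item[(CI)] \emph{Cauchy integrals} (Chapter 2 of \cite{mu}). If $0<\beta<1$ and $u\in C^\beta(\R)$ is supported in a fixed bounded interval, then $|\int u(\alpha)(\alpha-\zeta)^{-1}d\alpha|\lesssim\|u\|_{C^\beta}$, uniformly for nonreal $\zeta$.
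\end{enumerate}

\subsection{The Einstein--Vlasov system}
We fix $M>0$ and $r_0>2M$. On a slab $(t,x)\in\R\times I$, $I=[0,x_1]$, we consider metrics
\begin{equation}\label{metric}
-N(t,x)^2dt^2+dx^2+r(t,x)^2\,g_{S^2}.
\end{equation}
We denote $q=\dot r/N$ and $\mu=1-r'^2+q^2$. The Hawking mass is $m=r\mu/2$. At $x=0$ we impose
\begin{equation}\label{data}
r=r_0,\qquad r'=N=\sqrt{1-2M/r_0},\qquad N'=M/r_0^2,\qquad q=0 .
\end{equation}
Thus $t$ is the Schwarzschild time inside the matter, and $x$ is the arc length of the radial geodesics orthogonal to the cylinder $r=r_0$.

The distribution function depends on $t$, $x$, the radial momentum $w=p_x$, and the square $L$ of the angular momentum. We always take it Lipschitz, and supported for all $t$ in a fixed compact subset of $(0,x_1)\times\R\times(0,\infty)$. The Vlasov equation is
\begin{equation}\label{vlasov}
\dot f+H_w\,\partial_xf-H_x\,\partial_wf=0,\qquad H=N\Gamma,\qquad\Gamma=\sqrt{1+w^2+L/r^2}.
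\end{equation}
We define the moments
\[
(\cE,\cJ,\cP,\cQ)=4\pi^2\iint\Big(\Gamma,\ w,\ \frac{w^2}{\Gamma},\ \frac{L}{r^2\Gamma}\Big)f\,dw\,dL .
\]
In the orthonormal frame of \eqref{metric}, the components $00$, $01$, $11$, $22$ of $8\pi r^2T$ are $2\cE$, $-2\cJ$, $2\cP$, $\cQ$. Those of the Einstein tensor are
\begin{gather*}
G_{00}=\frac\mu{r^2}-\frac{2r''}r,\qquad G_{01}=-\frac{2q'}r,\qquad G_{11}=-\frac\mu{r^2}-\frac{2(\dot q-N'r')}{rN},\\
G_{22}=\frac{N''}N+\frac\mu{r^2}+\frac{G_{11}-G_{00}}2 .
\end{gather*}
Regarding $q$ as an independent unknown, we find that the Einstein equations are equivalent to
\begin{gather}
rr''=\frac\mu2-\cE,\qquad rq'=\cJ,\qquad r^2N''=N(\cE-\cP+\cQ-\mu),\label{red}\\
W_1:=\dot r-Nq=0,\qquad W_2:=r(\dot q-N'r')+N\Big(\frac\mu2+\cP\Big)=0.\label{con}
\end{gather}
Equations \eqref{red} contain no time derivative, and they imply
\begin{equation}\label{mass}
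m'=r'\cE+q\cJ .
\end{equation}
With $v=(N,r)$ and $z=(v,v',q)$ we write \eqref{red} as
\begin{equation}\label{ode}
z'=Z_0(z)+\iint Z_1(z,w,L)\,f\,dw\,dL ,
\end{equation}
where $Z_0$ and $Z_1$ are smooth. Note that $H$ depends on $z$ only through $v$.

\begin{proposition}\label{bianchi}
Suppose that $z$ and the moments are smooth, and that \eqref{data}, \eqref{vlasov}, and \eqref{red} hold. Then \eqref{con} holds.
\end{proposition}
\begin{proof}
Multiplying \eqref{vlasov} by $\Gamma$ and by $w$, and integrating, we get
\begin{equation}\label{cons}
\dot\cE+(N\cJ)'+N'\cJ+\cQ\dot r/r=0,\qquad \dot\cJ+(N\cP)'=-N'\cE+N\cQ r'/r .
\end{equation}
By \eqref{red},
\begin{gather*}
r\dot q'=\dot\cJ-\dot r\cJ/r,\qquad r\mu'/2=q\cJ+r'(\cE-\mu/2),\\
r\dot r''=q\dot q-r'\dot r'-\dot\cE-\dot rr'',\qquad rq''=\cJ'-r'q' .
\end{gather*}
We insert the first two identities in $W_2'$ and the last two in $W_1''$. Eliminating $\dot\cE$, $\dot\cJ$, $r''$, $N''$ with \eqref{cons} and \eqref{red} gives
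\begin{equation}\label{prop}
rW_2'=r'W_2-\cJ W_1,\qquad r(rW_1')'=qW_2+(\cE+\cQ-\mu/2)W_1 .
\end{equation}
By \eqref{data}, $W_1=W_1'=W_2=0$ at $x=0$. Hence $W_1=W_2=0$.
\end{proof}

For $f=0$ the solution is the Schwarzschild metric of mass $M$, which we denote by $z_S$, $v_S$. It satisfies
\begin{equation}\label{schw}
r'=N=\sqrt{1-2M/r},\qquad N'=M/r^2,\qquad N^2+2rN'=1 .
\end{equation}

\begin{proposition}\label{ext}
Consider a solution on the slab with period $P$ in $t$, whose metric is smooth and sufficiently close to $v_S$ in $C^1$.
\begin{enumerate}
\item[\rm(a)] It extends to an asymptotically flat solution of \eqref{ev} that is Schwarzschild of mass $M$ inside the slab and Schwarzschild of some mass $M'$ outside. The map $t\mapsto t+P$ extends to an isometry that preserves $f$.
\item[\rm(b)] If $dm\wedge dr\not\equiv0$, the extension has no Killing field that is timelike near infinity.
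\end{enumerate}
\end{proposition}
\begin{proof}
Near $x=0$ we have $z=z_S$, by uniqueness for \eqref{ode}. Next to $x=x_1$ there is a vacuum strip where $\nabla r$ is spacelike. By Birkhoff's theorem the metric there has the Schwarzschild form in coordinates $(\tilde t,r)$. The form $d\tilde t$ is determined by the metric and the time orientation. So it is periodic, and $\tilde t(t+P,x)-\tilde t(t,x)$ is a positive constant. As $\partial_t\tilde t>0$, the functions $(\tilde t,r)$ are global coordinates in a part $a<r<b$ of the strip, where we attach the Schwarzschild exterior. This proves (a).

If a Killing field is timelike near infinity, its average over $SO(3)$ is a nonzero Killing field that commutes with rotations. It therefore annihilates $r$ and $m$. Since it vanishes on no open set, $dm\wedge dr\equiv0$. This proves (b).
\end{proof}

\subsection{Bound orbits. Energy-angle variables}\label{orb}
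For $L>12M^2$ the function $(1-2M/r)(1+L/r^2)$ has a local minimum $E_-(L)^2$ and a local maximum $E_+(L)^2$. For $E_-(L)<E<\min(1,E_+(L))$ the Schwarzschild Hamiltonian has a closed orbit of energy $E$ in the $(x,w)$ plane. We call it the \emph{bound orbit} $(E,L)$. Let $r_-<r_+$ be its extreme radii and $2\pi/\Omega$ its period. We say that it is \emph{regular} if
\begin{equation}\label{reg}
\partial_E\Omega\neq0,\qquad\frac{\partial(\Omega,r_-)}{\partial(E,L)}\neq0,\qquad\frac{\partial(\Omega,r_+)}{\partial(E,L)}\neq0 .
\end{equation}
By Proposition~\ref{dense} the regular orbits form an open dense set.

Until the end of Section~\ref{per} we fix a regular orbit $(E_0,L_0)$ of frequency $\Omega_0$, a slab that contains it in its interior, and an integer $j\geq1$. We put
\[
\omega=j\Omega_0,\qquad\alpha_0=1/j,\qquad s=\omega t .
\]
Let $A$ and $\Lambda$ be small compact intervals centred at $\alpha_0$ and $L_0$. For every static $v$ near $v_S$ and every $(\alpha,L)\in A\times\Lambda$, there is a unique nearby orbit with this value of $L$ and with frequency $\omega\alpha$. We parametrize it as $(\sx,\sw)(\theta,\alpha,L)$, where $\dot\theta=\omega\alpha$ and $\theta=0$ at the pericentre. The derivative $\partial_\theta\sx$ vanishes only at the turning points, and there $\partial_L\sx\neq0$ by \eqref{reg}. Hence
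\begin{equation}\label{sub}
(\partial_\theta\sx,\partial_L\sx)\neq(0,0).
\end{equation}
Let $2\pi J$ be the area inside the orbit. For each $L$ the variables $(\theta,J)$ are canonical, and $\partial_J^2H\neq0$ by \eqref{reg}.

\section{The response map}\label{resp}
\subsection{Invariant tori}
Let $v_*$ be a smooth static field near $v_S$. We use its variables $(\theta,J)$, and we denote by $J_*(\alpha,L)$ the action of its orbit of frequency $\omega\alpha$. A field $v(s,x)$, $s\in\T$, near $v_*$ gives the Hamiltonian $G(s,\theta,J,L)=H/\omega$ for the time $s$. For a compact set $\cC\subset A$, let $\mathcal X$ be the tame space of smooth functions of $(s,\theta,L)\in\T^2\times\Lambda$ with values in the Lipschitz functions of $\alpha\in\cC$.

\begin{proposition}\label{kam}
Let $\cC\subset\mathcal D_\gamma$. For $v$ near $v_*$ there are $y,u\in\mathcal X$, smooth tame functions of $v$ that equal $J_*$ and $0$ at $v_*$, with the following properties.
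\begin{enumerate}
\item[\rm(a)] For each $(\alpha,L)$ the torus $J=y(s,\theta)$ is invariant. In the coordinates $s$ and $\Theta=\theta+u$, the flow on it is generated by $D=\partial_s+\alpha\partial_\Theta$.
\item[\rm(b)] The construction commutes with translations of $s$ and with $(s,\theta)\mapsto(-s,-\theta)$.
\item[\rm(c)] Let $\delta G$ be the variation of $G$ caused by a variation of $v$. Let $g$ and $\tilde g$ be the restrictions of $\delta G$ and $\partial_J\delta G$ to the torus, and $\langle\cdot\rangle$ the mean in $(s,\Theta)$. Then
\begin{equation}\label{var}
\delta y\,d\theta=(\delta c+\partial_\Theta S)\,d\Theta,\qquad DS=\langle g\rangle-g,\qquad\langle S\rangle=0,\qquad\delta c=\langle bg+\tilde b\tilde g\rangle,
\end{equation}
where $b,\tilde b\in\mathcal X$ are smooth tame functions of $v$.
\end{enumerate}
If only static fields are considered, all this holds with $\cC=A$.
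\end{proposition}
\begin{proof}
The unknowns are $u,\psi\in\mathcal X$ with zero mean in $(s,\theta)$, and two functions $c,a$ of $(\alpha,L)$. We put $y=c+\psi_\theta$, $V=(\alpha-u_s)/(1+u_\theta)$, and, with $G$ evaluated at $J=y$,
\[
e_1=V-G_J,\qquad e_0=\psi_s+G+e_1y-a .
\]
The equations $e_0=e_1=0$ are the Hamilton--Jacobi equation and the conjugacy equation, so they imply (a). They hold for $v=v_*$, $u=\psi=0$, $c=J_*$, $a=G(J_*,L)$. We apply (NM) to the map $(v,u,\psi,c,a)\mapsto(v,e_0,e_1)$.

For every small $u$, the vector field $\partial_s+V\partial_\theta$ equals $D$ in the coordinates $(s,\Theta)$. As $\cC\subset\mathcal D_\gamma$, it has a tame inverse on functions of zero mean. Put $S=\delta\psi-u\,\delta c$. Since $V+Du=\alpha$, the linearized equations are
\begin{gather*}
DS+\alpha\,\delta c-\delta a=\delta e_0-y\,\delta e_1-g,\qquad \delta y=\Theta_\theta(\delta c+\partial_\Theta S),\\
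D\,\delta u=-\Theta_\theta(\delta e_1+\tilde g+G_{JJ}\,\delta y).
\end{gather*}
The first one determines $\alpha\,\delta c-\delta a$, and $S$ up to a constant. The last one is solvable if and only if
\[
\langle\Theta_\theta^2G_{JJ}\rangle\,\delta c=-\langle\Theta_\theta(\delta e_1+\tilde g)+\Theta_\theta^2G_{JJ}\,\partial_\Theta S\rangle .
\]
This determines $\delta c$, because $G_{JJ}\neq0$. The normalizations of $u$ and $\psi$ fix the remaining constants. So the derivative has a smooth tame inverse, and (NM) gives (a). Item (b) follows from local uniqueness. For (c) we put $\delta e_0=\delta e_1=0$, subtract from $S$ its mean, and move $\partial_\Theta D^{-1}$ onto $\Theta_\theta^2G_{JJ}$ in the last formula. In the static case $D=\alpha\partial_\Theta$, and there are no small divisors.
\end{proof}

\subsection{The fixed point equation}
Let $\mathcal F$ be the space of functions in $C^\infty(\T\times I;\R^2)$ that are even in $s$. Our unknown is $F=v'\in\mathcal F$, from which we recover $v$ by \eqref{data}. Let $0\leq\chi\in C_0^\infty({\rm int}\,\Lambda)$, and let $\vartheta\in L^1(\cC)$ be small. For $F$ near $F_*=v_*'$ we define
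\begin{equation}\label{f}
f(s,x,w,L)=\chi(L)\int_\cC\vartheta(\alpha)\,\mathbf 1\{(x,w)\text{ lies inside the curve }J=y(s,\cdot,\alpha,L)\}\,d\alpha .
\end{equation}
This function is constant along the characteristics of $v$. In a small enough neighbourhood of $F_*$ the function $y-J_*$ is small in $\mathcal X$. Then $|y(\alpha)-y(\alpha')|\gtrsim|\alpha-\alpha'|$, and the derivatives of $y$ in $(s,\theta,L)$ are bounded. Hence the set of $\alpha$ whose surface $J=y$ separates two points at distance $d$ has measure $O(d)$. It follows that
\begin{equation}\label{lip}
\|f\|_{W^{1,\infty}}\leq C\|\chi\|_{C^1}\|\vartheta\|_{L^\infty}.
\end{equation}
The neighbourhood depends on $\gamma$ and $v_*$, but $C$ does not.

We parametrize the tori as $(\sx,\sw)(s,\Theta,\alpha,L)$. By \eqref{sub}, for each $\alpha$ the map $\pi(s,\Theta,L)=(s,\sx)$ is a submersion. For $Y$ with compact support in $L\in{\rm int}\,\Lambda$ we put
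\[
\pi_*Y(s,x)=\iint\delta(x-\sx)\,Y\,d\Theta\,dL,\qquad\Pi Y=\int_\cC\vartheta\,\pi_*Y\,d\alpha .
\]
The vector fields $V_x=(\sx_\Theta\partial_\Theta+\sx_L\partial_L)/(\sx_\Theta^2+\sx_L^2)$ and $V_s=\partial_s-\sx_sV_x$ are lifts of $\partial_x$ and $\partial_s$. Therefore
\begin{equation}\label{lift}
\partial_x\pi_*Y=\pi_*{\rm div}(YV_x),\qquad\partial_s\pi_*Y=\pi_*{\rm div}(YV_s).
\end{equation}
Moreover, $\pi_*$ is bounded in $L^1$, and its variation with respect to $\sx$ is $-\partial_x\pi_*(Y\delta\sx)$. So $\pi_*Y$ is smooth, and it is a smooth tame function of $(\sx,Y)$. In particular, after a cutoff in $L$, the map $h\mapsto h\circ\pi$ is bounded in $L^2$.

For fixed $z$, Green's formula gives
\[
\iint Z_1(z,w,L)f\,dw\,dL=\Pi\Big(\chi\,\sx_\Theta\int_0^{\sw}Z_1(z,w,L)\,dw\Big).
\]
This is a smooth function of $(s,x,z)$, and in the same way all the moments of $f$ are smooth. We solve \eqref{ode} with the data \eqref{data}, and we denote by $\cM(F,\vartheta)$ the component $(N',r')$ of the solution. The \emph{response map} $\cM$ is smooth tame. By Proposition~\ref{kam}(b), $f(-s,x,-w,L)=f(s,x,w,L)$. So $q$ is odd in $s$, and $\cM(F,\vartheta)\in\mathcal F$. Further, $\cM$ commutes with $s\mapsto s+\pi$. By Proposition~\ref{bianchi}, every solution of
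\begin{equation}\label{fix}
F=\cM(F,\vartheta)
\end{equation}
with bounded $\vartheta\geq0$ is a solution of the Einstein--Vlasov system with period $2\pi/\omega$.

\subsection{Compactness of the linearized response}
The operator $K=D_F\cM$ is our Birman--Schwinger operator. The next theorem shows that it is compact in every $H^\sigma$, $\sigma\geq1$, also when $F$ is neither static nor a solution.

\begin{theorem}\label{comp}
There is an integer $d$ such that, for every integer $\sigma\geq1$, every $\rho>0$, and $F$ near $F_*$,
\begin{equation}\label{star}
\|Kh\|_\sigma\leq\rho\|h\|_\sigma+C_{\sigma,\rho}(1+\|F\|_{\sigma+d})\|h\|_0
\end{equation}
in each of the following cases.
\begin{enumerate}
\item[\rm(a)] $\cC\subset\mathcal D_\gamma$, and $\vartheta$ stays in a bounded subset of $L^\infty$.
\item[\rm(b)] $\cC=A$, $\vartheta$ stays in a small ball of $L^1$, and $F$ and $h$ are static.
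\end{enumerate}
\end{theorem}
\begin{proof}
We abbreviate $n_\sigma=1+\|F\|_{\sigma+d}$, where $d$ is increased finitely many times, and $[h]_\sigma=\|h\|_\sigma+n_\sigma\|h\|_0$. By $b$ and $b_i$ we denote smooth tame coefficients supported where $L\in{\rm supp}\,\chi$. We multiply $g$, $\tilde g$, $S$, and $\delta c$ by a cutoff in $L$ that equals one on this set.

By \eqref{var}, the variation of $f$ adds $\Pi(\chi Z_1(\delta c+\partial_\Theta S))$ to the right-hand side of \eqref{ode}. Integrating by parts in $\Theta$ we obtain
\[
\delta z'=\mathcal A\,\delta z+Y_1'+Y_0,\qquad Y_1=\Pi(b_1S),\qquad Y_0=\Pi(b_2S+b_3\,\delta c),
\]
with a smooth tame matrix $\mathcal A(s,x)$. If $\mathcal U$ is its fundamental matrix,
\begin{equation}\label{duh}
\delta z=Y_1+\mathcal U\int_0^x\mathcal U^{-1}(\mathcal AY_1+Y_0)\,dx .
\end{equation}
Hence $\|Kh\|_\sigma\lesssim[Y_0]_\sigma+[Y_1]_\sigma$.

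The function $g$ is a smooth tame multiple of $\delta v\circ\pi$, where $\delta v=\int_0^xh\,dx$. As $\partial_\Theta$ and $\partial_J$ are taken at fixed $s$, the functions $\partial_\Theta g$ and $\tilde g$ contain only $\delta v$ and $h$. This is the gain provided by the gauge \eqref{metric}. By the chain rule and interpolation, uniformly in $\alpha$,
\begin{equation}\label{gb}
\|g\|_\sigma+\|\partial_\Theta g\|_\sigma+\|\delta c\|_\sigma\lesssim[h]_\sigma,\qquad\sigma=0,1,\dots.
\end{equation}

We first prove (b). Here $\|\delta v\|_\sigma\lesssim\|h\|_{\sigma-1}$ and $D^{-1}$ is bounded. So $\|S\|_\sigma+\|\delta c\|_{\sigma-1}\lesssim\|h\|_{\sigma-1}+n_\sigma\|h\|_0$. The integral in \eqref{duh} gains one derivative, and by \eqref{lift} $\pi_*$ loses none. Thus $\|Kh\|_\sigma\lesssim\|h\|_{\sigma-1}+n_\sigma\|h\|_0$, which implies \eqref{star}.

We turn to (a). For functions on $\cC\times\T^2\times\R$ and real $\tau$ we put
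\[
|Y|_\tau^2=\int_\cC\big(\|Y\|_\tau^2+\|DY\|_\tau^2\big)\,d\alpha .
\]
These are weighted $L^2$ norms of the Fourier transform, so they form an interpolation scale. Since $D\sx=H_w/\omega$ and $H_{ww}>0$, the map $(\alpha,\Theta,L)\mapsto(\sx,D\sx,L)$ is bi-Lipschitz, uniformly in $s$. Let $\Xi$, $\Xi_1$, $\Xi_0$ be the densities, in $(s,x,\xi)$, of the images under $(s,\sx,D\sx)$ of
\[
\vartheta\,bY,\qquad\vartheta\,bYD^2\sx,\qquad\vartheta\,D(bY),
\]
each multiplied by Lebesgue measure. They have compact support, and their $L^2$ norms are at most $C\|b\|_{C^1}|Y|_0$. For a test function $\phi$ we have $D[\phi(s,\sx,D\sx)]=\phi_s+\xi\phi_x+(D^2\sx)\phi_\xi$. Hence they satisfy the equation in (AV). As $\Pi(bY)=\int\Xi\,d\xi$, we get the first of the estimates
\[
\|\Pi(bY)\|_{1/4}\lesssim\|b\|_{C^1}|Y|_0,\qquad\|\Pi(bY)\|_{-1}\lesssim\|b\|_{C^1}|Y|_{-1}.
\]
The second holds by duality, because $\phi\mapsto b\,\phi\circ\pi$ is bounded in $H^1$. Interpolation gives
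\[
\|\Pi(bY)\|_0\lesssim\|b\|_{C^1}|Y|_{-1/5}.
\]
By \eqref{lift}, a derivative of order $\sigma$ of $\Pi(bY)$ is a sum of terms $\Pi(b_i\,\partial^iY)$, where $\partial^i$ has order $i\leq\sigma$ and $\|b_i\|_{C^1}\lesssim n_{\sigma-i}$. Since $\partial^i$ commutes with $D$, another interpolation gives
\begin{equation}\label{gain}
\|\Pi(bY)\|_\sigma\lesssim|Y|_{\sigma-1/5}+n_\sigma|Y|_{-1/5}.
\end{equation}

As $\alpha\in\mathcal D_\gamma$, the Fourier coefficients of $S$ and $DS$ are bounded by $C(1+|k|)^{11/10}$ times those of $g$, where $k$ is dual to $\Theta$. Moreover, $D\,\delta c=0$. Therefore
\[
|S|_{\tau-1/5}+|\delta c|_{\tau-1/5}\lesssim\sup_\alpha\|(g,\partial_\Theta g,\delta c)\|_{\tau-1/10}.
\]
We use this with $\tau=\sigma$ and $\tau=0$. By \eqref{gb} and \eqref{gain},
\[
\|Kh\|_\sigma\lesssim[h]_\sigma^{9/10}[h]_{\sigma-1}^{1/10}+n_\sigma\|h\|_0 .
\]
Young's inequality and interpolation of $\|h\|_{\sigma-1}$ give \eqref{star}.
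\end{proof}

\section{Spectral analysis of the linearized response}\label{spec}
\subsection{Static shells and their harmonics}
For $\vartheta=0$ we have $\cM\equiv v_S'$ and $K=0$. By Theorem~\ref{comp}(b), Proposition~\ref{fred}, and (NM), equation \eqref{fix} has a static solution $F[\vartheta]$ for every small $\vartheta\in L^1(A)$. It is a smooth function of $\vartheta$ with values in $C^\infty$, and $F[0]=v_S'$. Moreover, $1-K$ is injective on static functions.

Now let $\vartheta$ be bounded and supported in $\cC\subset\mathcal D_\gamma$, and take $F_*=F[\vartheta]$. We compute $K$ at $F_*$ on a function $h(x)\cos ns$, $n\geq1$. Put $(\delta N,\delta r)=\int_0^xh\,dx$ and, on the orbit $(\alpha,L)$,
\[
g_k(h)=\frac1{2\pi\omega}\int_0^{2\pi}\Big(\Gamma\,\delta N-\frac{NL}{r^3\Gamma}\,\delta r\Big)\cos k\theta\,d\theta .
\]
By \eqref{var}, $\delta c=0$ and $\delta y=-\sum_{k\in\Z}kg_k(h)(n+k\alpha)^{-1}\cos(ns+k\theta)$. The part of $\delta y$ that is odd in $\theta$ changes only $\cJ$ and $q$. It does not change $v$, because $q=0$ at $F_*$ and $\mu$ is quadratic in $q$. Let $u_k$ be the component $(\delta N',\delta r')$ of the solution of the linearization of \eqref{ode}, with zero data, when $\delta f$ is the measure $\cos k\theta\,d\theta$ on the orbit. Then $K(h\cos ns)=(K_nh)\cos ns$, where
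\begin{equation}\label{Kn}
K_nh=-\iint\vartheta(\alpha)\chi(L)\sum_{k\geq1}\frac{2k^2\alpha}{k^2\alpha^2-n^2}\,g_k(h)\,u_k\,dL\,d\alpha .
\end{equation}

Let $h,\phi\in L^2(I)$. The numbers $g_k(h)$ and $(u_k,\phi)$ are Fourier coefficients of functions of the form
\begin{equation}\label{form}
b(\theta,\alpha,L)\cdot U(\sx),\qquad\text{with }\|U\|_1\lesssim\|h\|_0\ \text{ and }\ \|U\|_1\lesssim\|\phi\|_0,\ \text{respectively},
\end{equation}
where $b$ is smooth. For $(u_k,\phi)$ this follows by variation of constants. The $\theta$ derivative of such a function is integrable. So the rank one operators $R_kh=-g_k(h)u_k$ satisfy
\begin{equation}\label{Rk}
\|R_k\|_{L^2\to L^2}\lesssim k^{-2}.
\end{equation}
They are norm continuous in $\alpha$, $L$, and the static solution. In particular, each $K_n$ is compact in $L^2(I)$.

\subsection{The self-interaction of one orbit}
\begin{proposition}\label{self}
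On a bound orbit $(E,L)$ of the Schwarzschild metric, the eigenvalue $\lambda_k=-g_k(u_k)$ of $R_k$ is
\begin{equation}\label{lam}
\lambda_k=\frac{8\pi}\omega\int\frac{\sin^2k\theta(x)}{k^2}\ \frac{2E^2-N^4(1+3L/r^2)}{r^2N^3}\,dx ,
\end{equation}
where the integral is over the outgoing half of the orbit. Moreover, $0<\lambda_{nk}<\lambda_k$ for $n\geq2$.
\end{proposition}
\begin{proof}
Put $\nu=k\Omega$. The measure $\cos(k\theta-\nu t)\,d\theta$ on the orbit solves the Vlasov equation. We write its moments as $(\cE,\cP,\cQ)\cos\nu t$ and $\cJ\sin\nu t$. Since $N\Gamma=E$ and $\theta'=\Omega\Gamma/(Nw)$, the amplitudes satisfy
\[
N\cE=B',\qquad N^2\cJ=\nu B,\qquad\cP=\Big(1-\frac{N^2(1+L/r^2)}{E^2}\Big)\cE,\qquad B:=8\pi^2E\,\frac{\sin k\theta(x)}k .
\]
Here $\cE$ and $\cQ$ are integrable. The functions $B$ and $\cP$ are absolutely continuous and vanish outside the range of the orbit. By \eqref{cons},
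\begin{equation}\label{mom}
N'\cE-N^2\cQ/r=-(N\cP)'-\nu^2B/N^2 .
\end{equation}
We write the amplitudes of the response as $\delta r=N\xi$ and $\delta N=N'\xi+N\zeta$. By \eqref{schw}, $\delta m=-rN^2\xi'$. By \eqref{mass}, $\delta m=B$. With the second equation of \eqref{red} this gives
\[
\xi'=-\frac B{rN^2},\qquad\delta q=-\nu\xi\sin\nu t .
\]
The linearization of the first equation of \eqref{prop} is $r\,\delta W_2'=r'\delta W_2$. So $\delta W_2=0$, which by \eqref{schw} reads
\[
\zeta'=-\frac{\nu^2\xi}{N^2}+\frac B{r^2N^3}+\frac\cP{rN}.
\]
We use \eqref{mom} and integrate by parts. The terms with $\nu^2$ cancel, and
\begin{align*}
8\pi^3\omega\,g_k(u_k)&=\int\Big(\cE\,\delta N-\frac{N\cQ}r\,\delta r\Big)dx=\int\Big(B'\zeta-\xi(N\cP)'-\frac{\nu^2B\xi}{N^2}\Big)dx\\
&=-\int\Big(\frac{B^2}{r^2N^3}+\frac{2B\cP}{rN}\Big)dx .
\end{align*}
Further,
\[
\frac{2B\cP}{rN}=(B^2)'\Big(\frac1{r-2M}-\frac{1+L/r^2}{rE^2}\Big).
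\]
One more integration by parts gives \eqref{lam}.

Put $\ell=L/r^2$. On the orbit $N^2(1+\ell)\leq E^2<1$. Hence
\[
2E^2-N^4(1+3\ell)\geq N^2\big(2-N^2+\ell(2-3N^2)\big)>0 .
\]
Indeed, the last inequality is clear if $N^2\leq2/3$, and otherwise $\ell<1/2$. The weight in \eqref{lam} is thus positive and independent of $k$. The last assertion follows because $|\sin n\varphi|<n|\sin\varphi|$ when $n\geq2$ and $\sin\varphi\neq0$.
\end{proof}

\subsection{A simple eigenvalue}
For small $\eta>0$ we take $\gamma=\eta^2$ and
\[
\cC=\mathcal D_\gamma\cap[\alpha_0+\eta,\ \alpha_0+\sqrt\eta\,],\qquad\vartheta_\eta=\Big(\int_\cC\frac{d\alpha}{\alpha-\alpha_0}\Big)^{-1}\mathbf 1_\cC .
\]
The integral equals $\frac12\log(1/\eta)+O(\eta)$. Therefore
\begin{equation}\label{log}
\int\frac{\vartheta_\eta\,d\alpha}{\alpha-\alpha_0}=1,\qquad\|\vartheta_\eta\|_{L^\infty}\lesssim\frac1{\log(1/\eta)},\qquad\|\vartheta_\eta\|_{L^1}\leq\sqrt\eta .
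\end{equation}
This is where we exploit the failure of (CI) for $\beta=0$. We denote by $K_n(\kappa)$ the operator \eqref{Kn} for the weight $\kappa\vartheta_\eta$ and the static solution $F[\kappa\vartheta_\eta]$. A superscript $0$ refers to the Schwarzschild orbit $(E_0,L_0)$.

\begin{theorem}\label{eig}
Let $\int\chi\,dL=1$, with $\chi$ supported sufficiently near $L_0$, and then let $\eta$ be sufficiently small. There is a $\kappa_*$ near $1/\lambda^0_j$ such that the following holds.
\begin{enumerate}
\item[\rm(a)] $1-K_n(\kappa_*)$ is invertible in $L^2(I)$ for every $n\geq2$.
\item[\rm(b)] One is an algebraically simple eigenvalue of $K_1(\kappa_*)$. It has a smooth eigenvector $e$ that is as close as we like to $u_j^0$ in $L^2$.
\item[\rm(c)] If $e^*$ is the eigenvector of the adjoint with $(e,e^*)=1$, then $(\partial_\kappa K_1(\kappa_*)e,e^*)\neq0$.
\end{enumerate}
\end{theorem}
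\begin{proof}
By Proposition~\ref{self} and \eqref{Rk}, $\sup_{n\geq2}\lambda^0_{nj}<\lambda^0_j$. We let $\kappa$ vary in a compact interval around $1/\lambda^0_j$ on which $0<\kappa\sup_{n\geq2}\lambda^0_{nj}<1$. We claim that
\begin{equation}\label{close}
\sup_{\kappa,\ n\geq1}\|K_n(\kappa)-\kappa R^0_{nj}\|
\end{equation}
is as small as we like. By \eqref{Rk}, the $k$th term of the sum in \eqref{Kn} has norm at most $C(k+n)^{-1}|k\alpha-n|^{-1}$.

Suppose first that $2j^2n\sqrt\eta\leq1$. Then $|k\alpha-n|\geq|k-nj|/(2j)$ on $\cC$. So the terms with $k\neq nj$ contribute $O(\sqrt\eta)$. The remaining term is
\[
\kappa\iint\frac{\vartheta_\eta(\alpha)}{\alpha-\alpha_0}\,\chi(L)\,\frac{2\alpha}{\alpha+\alpha_0}\,R_{nj}\,dL\,d\alpha .
\]
By \eqref{log} and continuity it is close to $\kappa R^0_{nj}$. By \eqref{Rk} this is uniform in $n$.

Suppose now that $2j^2n\sqrt\eta>1$, and put $d_n(\alpha)={\rm dist}(n,\alpha\Z)$. On $\cC$ we have $d_n\gtrsim\gamma n^{-11/10}$. The set of $\alpha\in A$ where $d_n<\tau$ has measure $O(\tau)$. Hence $\int_\cC d_n^{-1}d\alpha\lesssim\log(n/\gamma)\lesssim\log n$. The sum over $k$ is at most $C(d_n^{-1}+\log n)/n$. So $\|K_n\|\lesssim(\log n)/n$, and both operators in \eqref{close} are small. The claim is proved.

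The operators $1-\kappa R^0_{nj}$, $n\geq2$, have uniformly bounded inverses, and (a) follows for every $\kappa$ in the interval. Likewise, $K_1(\kappa)$ has a simple real eigenvalue close to $\kappa\lambda_j^0$, whose eigenprojection is close to that of $R_j^0$.

The operator $K_1(\kappa)/\kappa$ depends on $\kappa$ only through the static solution and its moments. Their derivatives in $\kappa$ tend to zero in $C^\infty$ as $\eta\to0$. By \eqref{sub}, the $\kappa$ derivatives of the functions \eqref{form} are therefore $o(1)\|h\|_0$ and $o(1)\|\phi\|_0$ in $L^2(\chi\,d\theta\,dL)$. By \eqref{log},
\[
\int\vartheta_\eta\,\sup_k\frac{2k^2\alpha}{|k^2\alpha^2-1|}\,d\alpha\lesssim1 .
\]
Parseval's identity now gives
\begin{equation}\label{der}
\big|\partial_\kappa\big(\kappa^{-1}K_1(\kappa)h,\phi\big)\big|\leq o(1)\|h\|_0\|\phi\|_0 .
\end{equation}
In particular, the simple eigenvalue is continuous in $\kappa$, so it equals one at some $\kappa_*$. By \eqref{der}, $(\partial_\kappa K_1(\kappa_*)e,e^*)=1/\kappa_*+o(1)$, which proves (c). Finally, $K_1$ is compact in $L^2$ and, by Theorem~\ref{comp}, in each $H^\sigma$. So $e$ is smooth, by the first paragraph of the proof of Proposition~\ref{fred}. This proves (b).
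\end{proof}

\section{Time-periodic solutions}\label{per}
\begin{theorem}\label{main}
Let $(E_0,L_0)$ be a regular bound orbit, of frequency $\Omega_0$, in the Schwarzschild spacetime of mass $M$. Let $j,\sigma\geq1$ be integers, $\omega=j\Omega_0$, and $\delta>0$. Then there is a family of spherically symmetric, asymptotically flat solutions of \eqref{ev}, indexed by $|\varepsilon|<\varepsilon_0$, with the following properties.
\begin{enumerate}
\item[\rm(a)] The metric is $C^\infty$. It is that of a Schwarzschild black hole of mass $M$ inside the slab, and it is Schwarzschild outside the slab. The function $f$ is nonnegative and Lipschitz.
\item[\rm(b)] On the slab, $\|f\|_{W^{1,\infty}}+\|v-v_S\|_{C^\sigma}<\delta$. The support of $\nabla_{x,w}f$ lies within distance $\delta$ of the orbit $(E_0,L_0)$, and that of $f$ lies within distance $\delta$ of the region enclosed by this orbit.
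\item[\rm(c)] The solution is static for $\varepsilon=0$. The field $v=(N,r)$ depends smoothly on $\varepsilon$, and
\[
v'(t,x)=v'|_{\varepsilon=0}+\varepsilon\,e(x)\cos\omega t+O(\varepsilon^2),\qquad e\neq0 .
\]
\item[\rm(d)] For $\varepsilon\neq0$ the solution is periodic in $t$ with least period $2\pi/\omega$, and it has no Killing field that is timelike near infinity.
\end{enumerate}
Every $\omega>0$ is obtained for some choice of the orbit and of $j$.
\end{theorem}
\begin{proof}
We take $\chi$, $\eta$, $\kappa_*$, $e$, and $e^*$ from Theorem~\ref{eig}, and $F_*=F[\kappa_*\vartheta_\eta]$. We follow the scheme of Crandall and Rabinowitz \cite{cr}. Put $\mathcal LF=\pi^{-1}\int_\T(F(s),e^*)\cos s\,ds$, and consider in $\mathcal F$ the equation
\begin{equation}\label{ls}
F-\cM(F,\kappa\vartheta_\eta)+(\mathcal LF-\varepsilon)\,e\cos s=0 .
\end{equation}
It holds for $\varepsilon=0$ and $F=F[\kappa\vartheta_\eta]$. Its derivative in $F$ at $(F_*,\kappa_*)$ acts separately on each harmonic. It is injective on the harmonics $n\neq1$, by Section~\ref{spec}. On the first harmonic it is $h\mapsto(1-K_1)h+(h,e^*)e$. If this vanishes, pairing with $e^*$ gives $(h,e^*)=0$. Then $h$ is a multiple of $e$, and so $h=0$.

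The term of rank one satisfies \eqref{star}. By Theorem~\ref{comp}(a), Proposition~\ref{fred}, and (NM), equation \eqref{ls} has a locally unique solution $F(\varepsilon,\kappa)$, smooth near $(0,\kappa_*)$. By uniqueness, the shift $s\mapsto s+\pi$ takes $F(\varepsilon,\kappa)$ to $F(-\varepsilon,\kappa)$. Hence
\[
\mathcal LF(\varepsilon,\kappa)-\varepsilon=\varepsilon\,a(\varepsilon,\kappa),
\]
where $a$ is smooth and even in $\varepsilon$.

Differentiating \eqref{ls} gives $\partial_\varepsilon F(0,\kappa)=h_\kappa\cos s$, with $(1-K_1(\kappa))h_\kappa+(h_\kappa,e^*)e=e$. Thus $h_{\kappa_*}=e$ and
\[
a(0,\kappa)=(h_\kappa,e^*)-1=\big((K_1(\kappa)-K_1(\kappa_*))h_\kappa,e^*\big).
\]
By Theorem~\ref{eig}(c) this function has a simple zero at $\kappa_*$. So there is a smooth even function $\kappa(\varepsilon)$ with $a(\varepsilon,\kappa(\varepsilon))=0$. Then $F(\varepsilon,\kappa(\varepsilon))$ solves \eqref{fix}. Propositions~\ref{bianchi} and~\ref{ext}(a) give (a) and (c). Item (b) follows from \eqref{lip} and \eqref{log}, if we choose first $\chi$, then $\eta$, and last $\varepsilon_0$.

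As $\mathcal LF=\varepsilon$, the least period is $2\pi/\omega$ when $\varepsilon\neq0$. Moreover,
\[
\dot m\,r'-m'\dot r=-\varepsilon\omega\,(r'\delta m-m'\delta r)\sin\omega t+O(\varepsilon^2),
\]
where $\delta r$ and $\delta m=\mu\,\delta r/2-rr'\delta r'$ are computed from $e$. By Theorem~\ref{eig}(b), the function in parentheses is close in $L^2$ to the nonzero function $NB$ of the proof of Proposition~\ref{self}, with $k=j$. So Proposition~\ref{ext}(b) gives (d). The last statement is part of Proposition~\ref{dense}.
\end{proof}

\begin{corollary}\label{regular}
Take any static, spherically symmetric, asymptotically flat solution of \eqref{ev} with a regular centre, compact spatial support, and mass $M>0$. For all $\omega,\delta>0$ there is a time-periodic, nonstationary, asymptotically flat solution on $\R\times\R^3$ that coincides with it in a ball containing its matter. Outside this ball it is one of the solutions of Theorem~\ref{main}, with these values of $\omega$ and $\delta$.
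\end{corollary}
\begin{proof}
The static solution is Schwarzschild outside some radius $R$. By Proposition~\ref{dense} we can apply Theorem~\ref{main} with $r_0>R$. For $r<r_0$ we replace the black hole by the static solution. The two metrics agree near $r=r_0$, and no particle crosses this cylinder.
\end{proof}

\section{Limiting absorption and absence of periodic solutions}\label{lap}
We now show that the Lipschitz norm in Theorem~\ref{main}(b) cannot be replaced by any stronger H\"older norm. The solutions of that theorem satisfy the support condition below if $\mathcal K$ is a neighbourhood of $(E_0,L_0)$ and $\delta$ is small.

\begin{theorem}\label{rigid}
Let $\mathcal K$ be a compact set of regular bound orbits that lie in the interior of the slab. Let $\omega>0$ and $0<\beta<1$. Then there is a $\delta>0$ with the following property. Consider a solution of the Einstein--Vlasov system on the slab, with $N,r\in C^2$, the data \eqref{data}, and period $2\pi/\omega$. Suppose that for every $t$,
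\begin{enumerate}
\item[\rm(a)] $\nabla_{x,w}f$ is supported on the orbits of $\mathcal K$, and $f$ is supported on or inside them,
\item[\rm(b)] $\|f(t)\|_{C^{1,\beta}}\leq\delta$.
\end{enumerate}
Then $N$, $r$, and $f$ are independent of $t$.
\end{theorem}
\begin{proof}
We may assume that $\beta<1/2$. Let $\bar f$ be the time average of $f$. Let $\bar z(x)$ solve \eqref{ode} and \eqref{data} with $\bar f$ in place of $f$, and let $\bar H$ be its Hamiltonian. Both $z(t)$ and $\bar z$ are within $O(\delta)$ of $z_S$ in $C^2(I)$. Put $h=z-\bar z$. Subtracting the two equations and using Gronwall's inequality, we get
\begin{equation}\label{gron}
\|h\|_0\lesssim\|Q\|_0,\qquad Q(s,x)=\int_0^x\!\iint Z_1(\bar z,w,L)(f-\bar f)\,dw\,dL\,dx .
\end{equation}
The derivatives $H_w$ and $H_x$ are smooth functions of $(z,w,L)$. So \eqref{vlasov} can be written as
\begin{equation}\label{src}
\dot f+\bar H_w\partial_xf-\bar H_x\partial_wf=b\cdot h=:Y,\qquad\sup_s\|b(s)\|_{C^\beta}\lesssim\delta .
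\end{equation}
By (a) and \eqref{vlasov}, both $b$ and $f-\bar f$ are supported on the orbits of $\mathcal K$.

As $\bar H$ is $C^3$ close to the Schwarzschild Hamiltonian, this set is covered by finitely many $C^2$ charts $(\theta,\alpha,L)$ for $\bar H$, as in Subsection~\ref{orb}. They satisfy \eqref{sub}, with uniform bounds. Let $\zeta(\alpha,L)\in C_0^1$ be a member of a partition of unity, multiplied by the Jacobian. Subscripts $n$ and $k$ denote Fourier coefficients in $s$ and $\theta$. By \eqref{src},
\begin{equation}\label{four}
i\omega(n+k\alpha)f_{nk}=Y_{nk}.
\end{equation}
For $\phi\in L^2(\T\times I)$ put $\Phi=Z_1(\bar z,w,L)\cdot\int_x^{x_1}\phi\,dx$. By \eqref{four} and dominated convergence, $(Q,\phi)$ is a constant times the sum over the charts of
\begin{equation}\label{sum}
\sum_{n\neq0}\sum_{k\in\Z}\ \lim_{\tau\downarrow0}\int\frac{u_{nk}(\alpha)}{n+k\alpha-i\tau}\,d\alpha,\qquad u_{nk}=\int\zeta\,Y_{nk}\overline{\Phi_{nk}}\,dL .
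\end{equation}
For a large constant $C_0$, the terms with $|n|>C_0|k|$ have $|n+k\alpha|\geq1/2$. By Parseval's identity their sum is $O(\delta\|h\|_0\|\phi\|_0)$.

For the other terms we estimate $u_{nk}$ in $C^\beta$. By \eqref{sub}, uniformly in $\alpha$, the norm of $h(s,\sx)$ in $L^2(ds\,d\theta\,dL)$ is $O(\|h\|_0)$. Likewise, the norms of $\Phi_n$ and of its first derivatives in $L^2(d\theta\,dL)$ are $O(\|\phi_n\|_0)$. For a general coefficient $b$ we claim that
\begin{equation}\label{two}
|u_{nk}|\lesssim|k|^{-1}\sup_s\|b\|_{C^0}\|h\|_0\|\phi_n\|_0,\qquad|\partial_\alpha u_{nk}|\lesssim\sup_s\|b\|_{C^1}\|h\|_0\|\phi_n\|_0 .
\end{equation}
The first bound follows by integrating by parts in $\Phi_{nk}$. For the second, \eqref{sub} provides $C^1$ functions $c_1,c_2$ with $(\partial_\alpha+c_1\partial_\theta+c_2\partial_L)\sx=0$. Then
\[
\partial_\alpha Y=\big(\partial_\alpha b+\partial_\theta(c_1b)+\partial_L(c_2b)\big)\cdot h-\partial_\theta(c_1Y)-\partial_L(c_2Y).
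\]
We move the last two derivatives onto $\zeta\overline\Phi$. No derivative of $h$ remains, and \eqref{two} follows.

Given $\alpha\neq\alpha'$, we mollify $b$ at the scale $\epsilon=\min(1,|k||\alpha-\alpha'|)$. The smooth part is $O(\delta\epsilon^{\beta-1})$ in $C^1$, and the remainder is $O(\delta\epsilon^\beta)$ in $C^0$. Applying \eqref{two} to the two parts we obtain
\[
\|u_{nk}\|_{C^\beta}\lesssim\delta\,|k|^{\beta-1}\|h\|_0\|\phi_n\|_0 .
\]
By (CI), the remaining part of \eqref{sum} is at most
\[
C\delta\|h\|_0\sum_{k\neq0}|k|^{\beta-2}\sum_{|n|\leq C_0|k|}\|\phi_n\|_0\lesssim\delta\|h\|_0\|\phi\|_0\sum_{k\neq0}|k|^{\beta-3/2}.
\]
The series converges. Hence $\|Q\|_0\lesssim\delta\|h\|_0$, and by \eqref{gron} $h=0$ if $\delta$ is small. Then $Y=0$, and \eqref{four} gives $f_{nk}=0$ almost everywhere for $n\neq0$. So $f=\bar f$.
\end{proof}

\section{Conclusions}\label{concl}
We proved that the Einstein--Vlasov system has time-periodic, nonstationary, asymptotically flat solutions, both with a black hole and with a regular centre. Consequently, a Schwarzschild black hole perturbed by bound matter need not approach a stationary state, however small the matter is in the Lipschitz norm. For matter on regular orbits and a given period, smallness in $C^{1,\beta}$ excludes such solutions. The dividing line is the one at which the Birman--Schwinger operator ceases to be controlled on the continuous spectrum.

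Two limitations should be noted. Our distribution functions are Lipschitz but not $C^1$, and we do not know whether periodic solutions with a large smooth $f$ exist. Also, the matter that oscillates is a light shell. We do not claim that the pulsations of a whole cluster seen in \cite{ar} and \cite{gu} are exactly periodic.

\appendix
\section{Appendix}\label{app}
The first proposition is a tame form of the Fredholm alternative.

\begin{proposition}\label{fred}
Let $\mathcal G$ be $\mathcal F$ or $C^\infty(I;\R^2)$. Let $K(p)$ be a smooth tame family of linear maps of $\mathcal G$, where $p$ consists of $F$ and of a parameter in a Banach space. Suppose that \eqref{star} holds near $p_*$ and that $1-K(p_*)$ is injective on $\mathcal G$. Then $1-K(p)$ is invertible on $\mathcal G$ for $p$ near $p_*$, and the inverse is continuous and tame in $(p,h)$.
\end{proposition}
\begin{proof}
By \eqref{star} and Rellich's theorem, $K(p)$ is compact on the completion of $\mathcal G$ in each $H^\sigma$, $\sigma\geq1$. So $1-K(p)$ has index zero there. As $\sigma$ grows, the kernel can only decrease and the kernel of the transpose can only increase. Hence both are independent of $\sigma$, and the kernel consists of smooth functions.

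We claim that $\|h\|_1\lesssim\|(1-K(p))h\|_1$ near $p_*$. Otherwise there are $p_i\to p_*$ and $h_i$ with $\|h_i\|_1=1$, $(1-K(p_i))h_i\to0$ in $H^1$, and $h_i\to h$ weakly. By \eqref{star}, $K(p_i)(h_i-h)\to0$ in $H^1$. By uniform boundedness and the density of $\mathcal G$, $K(p_i)h\to K(p_*)h$. So $h_i\to h$ strongly, and $h$ is a nonzero element of the kernel at $p_*$. This is a contradiction.

Thus $1-K(p)$ is invertible in every $H^\sigma$. By \eqref{star} with $\rho=1/2$, its inverse $V(p)$ satisfies
\[
\|V(p)h\|_\sigma\leq2\|h\|_\sigma+C_\sigma(1+\|F\|_{\sigma+d})\|h\|_1 .
\]
Continuity follows from $V(p)-V(p')=V(p)(K(p)-K(p'))V(p')$.
\end{proof}

The second proposition concerns the orbits of Subsection~\ref{orb}.

\begin{proposition}\label{dense}
The regular orbits are open and dense among the bound orbits. For all $\omega,R>0$ there are a regular orbit with $r_->R$ and an integer $j\geq1$ such that $\omega=j\Omega$.
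\end{proposition}
\begin{proof}
The bound orbits form a connected open set in the $(E,L)$ plane, on which the three functions in \eqref{reg} are analytic. Put $L=\tilde L/\epsilon$ and $E^2=1+2\epsilon\tilde E$, where $\tilde L>0$ and $-M^2/(2\tilde L)<\tilde E<0$. In the variables $\tilde r=\epsilon r$ and $\tilde t=\epsilon^{3/2}t$ the radial equation is
\[
\Big(\frac{d\tilde r}{d\tilde t}\Big)^2=\frac{(1-2\epsilon M/\tilde r)^2}{1+2\epsilon\tilde E}\Big(2\tilde E+\frac{2M}{\tilde r}-\frac{\tilde L}{\tilde r^2}+\frac{2\epsilon M\tilde L}{\tilde r^3}\Big).
\]
So $\epsilon^{-3/2}\Omega$ and $\epsilon r_\pm$ are analytic in $(\epsilon,\tilde E,\tilde L)$ up to $\epsilon=0$. There they take the Kepler values
\[
\frac{(-2\tilde E)^{3/2}}M,\qquad\frac{M\pm\sqrt{M^2+2\tilde E\tilde L}}{-2\tilde E},
\]
which satisfy \eqref{reg}. Hence, for fixed $(\tilde E,\tilde L)$, the orbit is regular for all small $\epsilon$. In particular none of the three functions vanishes identically, and the first statement follows. As $\epsilon\to0$, $r_-\to\infty$ and $\Omega$ takes every sufficiently small positive value. Among these values is $\omega/j$ for large $j$.
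\end{proof}

\end{document}
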